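% Claude. Autonomous unpublished manuscript
\documentstyle{amsppt} \magnification 1200
\UseAMSsymbols
\NoBlackBoxes
\TagsOnRight
\NoRunningHeads
\parskip=\medskipamount
\def\ve{\varepsilon}
\def\vp{\varphi}
\def\cO{\Cal O}
\def\cP{\Cal P}
\def\E{\Bbb E}
\def\fp{\frak p}
\def\fq{\frak q}

\topmatter
\title
A prime number theorem for unipotent flows over number fields
\endtitle
\abstract
Let $K$ be a number field other than $\Bbb Q$ and the imaginary quadratic fields. We show that every dense orbit of a unipotent action of $K\otimes\Bbb R$ on an irreducible quotient of a semisimple group is equidistributed along the prime elements of $K$, ordered by height. The same holds for actions of polynomial complexity that are mixing of all orders at a superlogarithmic rate. Over $\Bbb Q$, all but countably many non-periodic horocycles are dense at prime times.
\endabstract
\endtopmatter

\document

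\noindent
{\bf (0). Introduction and Preliminaries}

Our starting point is Bourgain's paper \cite{B1}, which contains two kinds of results. Moebius disjointness is proved there for rank-one systems with bounded parameters. The main tools are the criterion of \cite{Ka}, \cite{B-S-Z} and the disjointness of powers $T^p$, $T^q$. A prime number theorem, meaning equidistribution of every orbit $(T^px)$ over the primes $p$, is proved for certain rigid systems, whose exponential sums have very small $L^1$-norm.

The second problem is much the harder one, and disjointness of powers does not solve it (see \cite{K-L-R} and the discussion in \cite{F-K-R}). Its best known open case is the conjecture of Margulis \cite{M} that every non-periodic horocycle orbit is equidistributed at prime times. This holds for almost every point \cite{B2}; see \cite{Kz} for bounds on the dimension of exceptional sets. For individual orbits, the known results are non-concentration at primes \cite{S-U}, \cite{St}, density at almost primes \cite{S-U}, \cite{Mc}, and equidistribution at products of two primes on the modular surface and on compact arithmetic surfaces \cite{F-K-R}. Density at primes on the modular surface is known under the Hardy-Littlewood conjecture \cite{K-R}.

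We prove the analogue of Margulis' conjecture, with the primes ordered by height, over every number field with infinitely many units.

Let $K$ have degree $d$, ring of integers $\cO$ and unit group $U$ of rank $r$. Put $K_\infty=K\otimes\Bbb R$. For an archimedean place $v$, let $|n|_v$ be the modulus of the corresponding conjugate of $n$, and $d_v\in\{1,2\}$ the local degree. Set $\Vert n\Vert=\max_v|n|_v$. Let $\cP$ be the set of prime elements, that is, of generators of non-zero principal prime ideals. We order $\cP$ either by height,
$$
\cP_Y=\Big\{\pi\in\cP;\ \prod_v\max(1,|\pi|_v)^{d_v}\leq Y\Big\},\tag 0.1
$$
or by norm, with a bound on the eccentricity,
$$
\cP_Y=\{\pi\in\cP;\ |N\pi|\leq Y,\ \Vert\pi\Vert\leq e^\rho|N\pi|^{1/d}\}.\tag 0.2
$$
In (0.2), $\rho=\rho(Y)\leq\frac{\log Y}{2d^2}$ tends to infinity, as slowly as one wishes. We write $\E$ for the average over a finite set.

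\proclaim{Theorem 1} Assume $r\geq1$. Let $G\subset SL_s(\Bbb R)$ be a closed connected semisimple group without compact factors, $\Gamma$ an irreducible lattice and $m$ the invariant probability measure on $G/\Gamma$. Let $u:K_\infty\to G$ be an injective continuous homomorphism with unipotent image. If $u(K_\infty)x$ is dense in $G/\Gamma$, then for every bounded continuous $f$
$$
\lim_{Y\to\infty}\E_{\pi\in\cP_Y}f(u(\pi)x)=\int f\,dm.
$$
\endproclaim

The basic example is $G=SL_2(K_\infty)$ with its upper triangular unipotent group, and $\Gamma=SL_2(\cO)$ or any other irreducible lattice. If $\Gamma$ is cocompact, every orbit in this example is dense \cite{V}. In general no relation between $\Gamma$ and $K$ is required, and there is no Diophantine condition on $x$.

Theorem 1 is a case of a criterion in topological dynamics. A {\it box} is a set
$$
B=\{n\in\cO;\ |n|_v\leq t_v\text{ for all }v\}.
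$$
We put $V(B)=\prod t_v^{d_v}$ and $z(B)=\min t_v$. Fix a $\Bbb Z$-basis of $\cO$, and let $C_H$ be the cube of elements with all coordinates in $\{0,\ldots,H-1\}$.

A function $F:\cO\to\Bbb R$ has {\it complexity} $(A,\kappa)$ if, for every integer $H\geq1$, there is a family $\Cal W_H$ of at most $AH^\kappa$ functions on $C_H$ such that
$$
\min_{w\in\Cal W_H}\ \max_{h\in C_H}|F(n+h)-w(h)|\leq\frac1H\quad\text{ for all }n\in\cO.\tag 0.3
$$
Here $\kappa\geq1$ is an integer. If $|F|\leq1$, we take $|w|\leq1$.

Let $T=(T^n)_{n\in\cO}$ be an action of the additive group $\cO$ by homeomorphisms of a locally compact second countable space $X$, preserving a probability measure $m$. Call $x\in X$ {\it generic} if $\E_{n\in B}\,\delta_{T^nx}\to m$ as $z(B)\to\infty$. In a compact uniquely ergodic system every point is generic. Fix a uniformly dense subalgebra $\Cal A$ of the real functions in $C_c(X)$, and consider the following conditions.

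\itemitem{(C)} There is $\kappa$ such that, for each $f\in\Cal A$, the function $n\mapsto f(T^nx)$ has complexity $(A,\kappa)$ for some $A$.

\itemitem{(M)} For all $k\geq2$, $f_1,\ldots,f_k\in\Cal A$ and $D>0$,
$$
\int\prod_if_i\circ T^{n_i}\,dm-\prod_i\int f_i\,dm\ll\Big(\log\big(2+\min_{i\not=j}\Vert n_i-n_j\Vert\big)\Big)^{-D}.
$$

\itemitem{(D)} $T$ is weakly mixing and, for all but finitely many $\ve\in U$, it is disjoint from the action $(T^{\ve n})_{n\in\cO}$.

\proclaim{Theorem 2} Assume $r\geq1$. Let $x$ be generic and satisfy {\rm(C)}, and assume either {\rm(M)} or {\rm(D)}. Then for every bounded continuous $f$
$$
\lim_{Y\to\infty}\E_{\pi\in\cP_Y}f(T^\pi x)=\int f\,dm.
$$
\endproclaim

Condition (D) is the counterpart of the disjointness of powers studied in \cite{B1}. Here it gives a prime number theorem.

We will prove something more precise (Theorem 8). Given finitely many units $\ve$ and a large box $B$, the primes are badly distributed in only a bounded number of the boxes $\ve B$, and the bound does not depend on how many units were given. We cannot exclude that one prescribed shape of box is bad. In particular, Margulis' conjecture itself, which is the case $K=\Bbb Q$, is not proved here. In that case the method gives the following, where $G=PSL_2(\Bbb R)$ and $u(t)$ is the horocycle flow.

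\proclaim{Theorem 10} Let $\Gamma$ be a lattice in $G$. For all non-periodic $x\in G/\Gamma$ outside a countable union of horocycles, $\E_{p\leq Y}\,\delta_{u(p)x}\to m$ as $Y\to\infty$ in a set of upper logarithmic density one. In particular $\{u(p)x\}$ is dense. Apart from countably many conjugacy classes of lattices $\Gamma$, this holds for every non-periodic $x$.
\endproclaim

The proof has three steps. First, $\cP$ is invariant under $U$. Hence Bessel's inequality reduces the problem to the near orthogonality of the functions $f(T^{\ve n}x)$, $\ve\in U$, with respect to a sieve majorant $\nu$ of the primes. This is modelled on the argument of \cite{Ka}, \cite{B-S-Z}, with units in place of small prime factors.

Second, against any function of polynomial complexity, $\nu$ may be replaced by a periodic weight (\S1). This step uses no rate of equidistribution, unlike the sieve estimates in \cite{S-U}, \cite{St}. That is why every generic point can be treated.

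Third, the periodic weight needed for the unit $\ve$ has $L^2$-norm at most a power of $\log\Vert\ve\Vert$. A moment estimate, based on (C) and (M), overcomes this loss (\S2).

Theorem 1 is deduced in \S3 and Theorem 10 in \S4.

We record two preliminary facts. Implied constants may always depend on $K$. Let $z(B)$ be large and $V=V(B)$, so that $|B|\asymp V$. By Dirichlet's unit theorem, a principal ideal $\frak a\not=0$ of norm at most $V$ has $O\big((1+\log\frac V{N\frak a})^r\big)$ generators in $B$. It has at least one if $N\frak a\leq cV$, for a suitable $c>0$. The prime ideal theorem for the principal class then gives
$$
|\cP\cap B|\asymp\frac{|B|}{\log V}.\tag 0.4
$$

Next, let $|F_1|,|F_2|\leq1$ have complexities $(A_1,\kappa)$ and $(A_2,\kappa)$. Using (0.3) with $2H$,
$$
F_1F_2\text{ has complexity }(4^\kappa A_1A_2,\,2\kappa).\tag 0.5
$$
For $\ve\in U$, the set $\ve C_H$ lies in a translate of a cube $C_{H'}$ with $H\leq H'\ll\Vert\ve\Vert H$. Hence
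$$
n\mapsto F_1(\ve n)\text{ has complexity }\big(O_\kappa(A_1\Vert\ve\Vert^\kappa),\,\kappa\big).\tag 0.6
$$

\bigskip

\noindent
{\bf (1). Sieve Weights and Functions of Polynomial Complexity}

All ideals in this section are squarefree. The functions $\mu$, $\phi$, $\omega$ have their usual meaning. Define the Ramanujan sums
$$
c_\fq(n)=\prod_{\fp|\fq}\big(N\fp\cdot1_{n\in\fp}-1\big)=\sum_{\chi\in\Cal X_\fq}\chi(n).\tag 1.1
$$
Here $\Cal X_\fq$ consists of the $\phi(\fq)$ additive characters of $\cO/\fq$ that are non-trivial on each factor $\cO/\fp$. As sets of characters of $\cO$, the $\Cal X_\fq$ are pairwise disjoint.

For $R\geq2$, we use Selberg's weight
$$
\nu(n)=\frac1{\Cal G}\Big(\sum_{N\frak a\leq R}\frac{\mu(\frak a)}{\phi(\frak a)}c_{\frak a}(n)\Big)^2,\qquad
\Cal G=\sum_{N\frak a\leq R}\frac1{\phi(\frak a)}\gg\log R.
$$
If $\pi\in\cP$ and $|N\pi|>R$, then $c_{\frak a}(\pi)=\mu(\frak a)$ throughout the sum. Thus
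$$
\nu\geq0,\qquad\nu(\ve n)=\nu(n)\ \ (\ve\in U),\qquad\nu(\pi)=\Cal G\ \text{ if }|N\pi|>R.\tag 1.2
$$
The next lemma is the number field form of a standard expansion (cf\. \cite{R-R}, \cite{G-T}).

\proclaim{Lemma 3} We have $\nu=\sum_{N\fq\leq R^2}\lambda(\fq)c_\fq$, with $|\lambda(\fq)|\leq3^{\omega(\fq)}/\phi(\fq)$. For $Q\geq2$, the periodic function $\nu_Q=\sum_{N\fq\leq Q}\lambda(\fq)c_\fq$ has mean square
$$
\Vert\nu_Q\Vert_2^2\ll(\log Q)^9.\tag 1.3
$$
\endproclaim

\noindent
{\bf Proof.} Since $c_\fp^2=(N\fp-2)c_\fp+(N\fp-1)$, we have
$$
c_{\frak g}^2=\sum_{\frak e\frak f=\frak g}\phi(\frak f)\Big(\prod_{\fp|\frak e}(N\fp-2)\Big)c_{\frak e}.
$$
Expand the square defining $\nu$ as a sum over $\frak a=\frak a'\frak g$ and $\frak b=\frak b'\frak g$, where $\frak g=(\frak a,\frak b)$. Each quadruple $(\frak a',\frak b',\frak e,\frak f)$ contributes a multiple of $c_\fq$, with $\fq=\frak a'\frak b'\frak e$. Its coefficient is at most $\big(\Cal G\phi(\fq)\phi(\frak f)\big)^{-1}$ in absolute value. The sum of $1/\phi(\frak f)$ is at most $\Cal G$, and $\fq$ has $3^{\omega(\fq)}$ such factorizations. This bounds $\lambda(\fq)$.

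By (1.1) and Mertens' estimate in $K$,
$$
\Vert\nu_Q\Vert_2^2=\sum_{N\fq\leq Q}\lambda(\fq)^2\phi(\fq)\leq\prod_{N\fp\leq Q}\Big(1+\frac9{N\fp-1}\Big)\ll(\log Q)^9,
$$
proving (1.3).

\proclaim{Lemma 4} Let $|\Phi|\leq1$ have complexity $(A,\kappa)$, and let $Q_0\geq\max(A,2)$ be an integer. If $z(B)\geq R^{8\kappa+16}$, then
$$
\E_B\,\nu\Phi=\E_B\,\nu_{Q_0}\Phi+O_\kappa(Q_0^{-1/6}).\tag 1.4
$$
\endproclaim

\noindent
{\bf Proof.} By Lemma 3, $\lambda(\fq)\ll(N\fq)^{-5/6}$. It therefore suffices to show that
$$
\sum_{Q<N\fq\leq2Q}|\E_B\,\Phi c_\fq|\ll_\kappa Q^{2/3}\quad\text{ for }Q=2^jQ_0<R^2.\tag 1.5
$$
Below, $\fq$ runs over the $O(Q)$ ideals in (1.5). In particular $\sum_\fq\Vert c_\fq\Vert_\infty\ll Q^2$. Put
$$
H=Q^4,\qquad L=Q^{4\kappa+6}.
$$

Tile $\cO$ by translates of $C_L$. The tiles that meet both $B$ and its complement account for a proportion $O(L/z(B))=O(Q^{-2})$ of $B$. They contribute $O(1)$ to (1.5). Hence we may replace $B$ by a single tile.

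Divide this tile into $M$ cubes $s+C_H$, where
$$
M=(L/H)^d\geq Q^{4\kappa+2}\geq AH^\kappa Q.\tag 1.6
$$
Partition the corners $s$ into classes $S_w$, $w\in\Cal W_H$, such that $|\Phi(s+h)-w(h)|\leq1/H$ for $s\in S_w$ and $h\in C_H$. Define
$$
g_{w,\fq}(s)=\E_{h\in C_H}w(h)c_\fq(s+h)=\sum_{\chi\in\Cal X_\fq}\chi(s)\,\E_{C_H}w\chi.
$$
This is a function on $\cO/\fq$. Up to an error $O(Q^2/H)$, the sum to be estimated is at most
$$
\frac1M\sum_w\sum_\fq\Big|\sum_{s\in S_w}g_{w,\fq}(s)\Big|.\tag 1.7
$$

There are $O(Q^2)$ characters in $\bigcup_\fq\Cal X_\fq$, each of order at most $2Q$. For two distinct ones, $\chi\overline{\chi'}$ maps some basis vector to a root of unity different from $1$, of order at most $4Q^2$. So $|\E_{C_H}\chi\overline{\chi'}|\ll Q^2/H=Q^{-2}$. The Gram matrix of these characters on $C_H$ thus has bounded row sums, and hence bounded norm. It follows that
$$
\sum_\fq\sum_{y\in\cO/\fq}|g_{w,\fq}(y)|^2=\sum_\fq N\fq\sum_{\chi\in\Cal X_\fq}|\E_{C_H}w\chi|^2\ll Q.\tag 1.8
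$$

Next we count congruent pairs, as in Gallagher's larger sieve \cite{G}. If $s\not=s'$ are corners, then $0<|N(s-s')|\ll L^d$. By the divisor bound, $s-s'$ lies in $O_\kappa(Q^{1/3})$ ideals. Hence
$$
\sum_\fq\sum_{y\in\cO/\fq}|S_w\cap(y+\fq)|^2\ll_\kappa Q|S_w|+Q^{1/3}|S_w|^2.\tag 1.9
$$

From (1.8), (1.9) and the Cauchy-Schwarz inequality,
$$
(1.7)\ll_\kappa\frac1M\sum_w\big(Q|S_w|^{1/2}+Q^{2/3}|S_w|\big)\leq Q\Big(\frac{AH^\kappa}M\Big)^{1/2}+Q^{2/3}.
$$
By (1.6) the first term is at most $Q^{1/2}$. This proves (1.5) and the lemma.

Taking $\Phi=1$, $\kappa=1$ and $Q_0=2$, we get in particular
$$
\E_B\,\nu\ll1\quad\text{ if }z(B)\geq R^{24}.\tag 1.10
$$

Fix $\kappa$ and $0<\eta\leq1$. Call $B$ {\it $\eta$-thick} if $z(B)\geq V(B)^\eta$. From now on, the weight $\nu$ attached to a box $B$ is the one with
$$
R=V(B)^\theta,\qquad\theta=\frac\eta{32\kappa+32}.\tag 1.11
$$
Then Lemma 4 applies to functions of complexity $(A,2\kappa)$ on $\frac\eta2$-thick boxes. The boxes $B$ and $\ve B$ have the same weight. Limits over boxes are taken as $V(B)\to\infty$.

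\proclaim{Lemma 5} Let $F_1,\ldots,F_J:\cO\to[-1,1]$. Put $M_{ij}=\limsup_B|\E_B\,\nu F_iF_j|$, where $B$ runs over $\eta$-thick boxes. Then, over the same boxes,
$$
\limsup_B\ \sup_a\ \sum_{j=1}^J\big(\E_{\cP\cap B}\,aF_j\big)^2\ll\frac1\theta\max_i\sum_jM_{ij}.\tag 1.12
$$
The supremum is over all $a:\cP\to[-1,1]$, and the implied constant depends only on $K$.
\endproclaim

\noindent
{\bf Proof.} Put $b_j=\E_{\cP\cap B}\,aF_j$, $\sigma=\sum b_j^2$ and $\Psi=\sum b_jF_j$. Then $|\Psi|\leq J$ and $\sigma=\E_{\cP\cap B}\,a\Psi$.

The box contains $O(R(\log V)^r)=o(|\cP\cap B|)$ prime elements of norm at most $R$. So by the Cauchy-Schwarz inequality, (1.2) and (0.4),
$$
\sigma^2\leq\E_{\cP\cap B}\Psi^2\ll\frac1\theta\,\E_B\,\nu\Psi^2+o(1)\leq\frac\sigma\theta\max_i\sum_jM_{ij}+o(1).
$$
In the last step we used $2|b_ib_j|\leq b_i^2+b_j^2$. The terms $o(1)$ are uniform in $a$, and (1.12) follows.

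\bigskip

\noindent
{\bf (2). A Bessel Inequality for Unit Multiples}

Call $T$ {\it totally ergodic} if every subgroup of finite index in $\cO$ acts ergodically. This holds for weakly mixing actions, hence under (M) or (D).

\proclaim{Lemma 6} Let $T$ be totally ergodic, $x$ generic, and $\vp$ bounded and continuous.

{\rm(i)} For every ideal $\frak m\not=0$, $y\in\cO$ and $\ve\in U$,
$$
\E_{n\in B\cap(y+\frak m)}\,\vp(T^{\ve n}x)\to\int\vp\,dm\quad\text{ as }z(B)\to\infty.
$$

{\rm(ii)} Assume that $|\vp|\leq1$, that $\int\vp\,dm=0$, and that $\Phi(n)=\vp(T^nx)$ has complexity $(A,2\kappa)$. Then $\E_B\,\nu\Phi\to0$ over $\frac\eta2$-thick boxes.
\endproclaim

\noindent
{\bf Proof.} The empirical measures in (i) are at most $N\frak m+o(1)$ times those of the boxes $\ve B$, which tend to $m$. So they are tight, and each limit point is absolutely continuous with respect to $m$. A limit point is also invariant under $\frak m$, and hence equals $m$. This proves (i).

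By (i), $\E_B\,c_\fq\Phi\to0$ for each fixed $\fq$. Thus $\E_B\,\nu_{Q_0}\Phi\to0$ for each fixed $Q_0$. Letting $Q_0\to\infty$ in (1.4) gives (ii).

For the rest of this section, $x$ is generic and satisfies (C), and either (M) or (D) holds. Given $f\in\Cal A$, put
$$
f_0=c\Big(f-\int f\,dm\Big),\qquad F(n)=f_0(T^nx),
$$
where $0<c\leq1$ is chosen so that $|f_0|\leq1$. Then $F$ has complexity $(A,\kappa)$ for some $A$. Implied constants may now depend on the system, on $f$ and on $A$. For $\ve\in U$ define
$$
\Phi_\ve(n)=F(n)F(\ve n),\qquad\gamma(\ve)=\limsup_B|\E_B\,\nu\Phi_\ve|,\tag 2.1
$$
where $B$ runs over $\frac\eta2$-thick boxes.

\proclaim{Lemma 7} We have $\sum_{\ve\in U}\gamma(\ve)<\infty$.
\endproclaim

\noindent
{\bf Proof.} By (1.10), $\gamma(\ve)\ll1$, so finitely many units may be ignored. By (0.5) and (0.6), $\Phi_\ve$ has complexity $(A_\ve,2\kappa)$, with $A_\ve\ll\Vert\ve\Vert^\kappa$.

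Assume (D). Every limit point of $\E_{n\in B}\,\delta_{(T^nx,T^{\ve n}x)}$ is a joining of the two actions. For all but finitely many $\ve$, the point $(x,x)$ is therefore generic for $m\times m$ under the weakly mixing action $T^n\times T^{\ve n}$. Lemma 6(ii), applied to $f_0\otimes f_0$, gives $\gamma(\ve)=0$.

Assume now (M). Put $\ell=\log\Vert\ve\Vert$. There are $O(\ell_0^r)$ units with $\ell\leq\ell_0$, for $\ell_0\geq1$. It suffices to prove that, for large $\ell$,
$$
\gamma(\ve)\ll\ell^{-r-1}.\tag 2.2
$$

Apply Lemma 4 with $Q_0=\lceil\max(A_\ve,e^\ell)\rceil$, along a sequence of boxes realizing the limsup in (2.1). The finitely many coefficients of $\nu_{Q_0}$ are bounded. Passing to a subsequence, we may assume that $\nu_{Q_0}$ converges to a function $\psi$, which is periodic modulo an ideal $\frak m\not=0$. By (1.3) and (1.4),
$$
\Vert\psi\Vert_2\ll\ell^{9/2},\qquad\gamma(\ve)\leq\limsup_B|\E_B\,\psi\Phi_\ve|+O(e^{-\ell/6}).\tag 2.3
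$$
Choose
$$
H=\lceil\ell^{4r+22}\rceil,\qquad k=4\kappa.
$$
We claim that for all real coefficients $(\beta_h)_{h\in C_H}$,
$$
\Big\Vert\sum_{h\in C_H}\beta_h\,f_0\circ T^{\ve h}\Big\Vert_{L^k(m)}\ll\Big(\sum_h\beta_h^2\Big)^{1/2}.\tag 2.4
$$

Let $h\not=h'$ be in $C_H$. Then $|N(h-h')|\geq1$, while all conjugates of $h-h'$ are $O(H)$. So $|h-h'|_v\gg H^{1-d}$ for every $v$. Taking the place where $\ve$ is largest, we get for large $\ell$
$$
\Vert\ve h-\ve h'\Vert\geq e^{\ell/2}.\tag 2.5
$$

Expand the $k$-th power of the left side of (2.4) as a sum over $(h_1,\ldots,h_k)$. Consider first the tuples in which every value occurs at least twice. Since $|f_0|\leq1$ and $\sum|\beta_h|^j\leq(\sum\beta_h^2)^{j/2}$ for $j\geq2$, they contribute $O\big((\sum\beta_h^2)^{k/2}\big)$.

In any other tuple, group the equal values. The integrand becomes a product of powers of $f_0$, at times separated as in (2.5). One factor is $f_0$ itself, which has mean zero. By multilinearity, (M) extends to the algebra $\Cal A+\Bbb R$, which contains these powers. So the integral is $O_D(\ell^{-D})$ for every $D$, and in particular it is $O(H^{-dk/2})$. These tuples contribute
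$$
\ll H^{-dk/2}\Big(\sum_h|\beta_h|\Big)^k\leq\Big(\sum_h\beta_h^2\Big)^{k/2}.
$$
This proves (2.4).

Return to (2.3). Average over the shifts $h\in C_H$, and apply (0.3) to the factor $F(n+h)$. As $V(B)\to\infty$,
$$
\align
|\E_B\,\psi\Phi_\ve|&\leq\E_{n\in B}\big|\E_{h\in C_H}\psi(n+h)F(n+h)f_0(T^{\ve h}T^{\ve n}x)\big|+o(1)\\
&\leq\E_{n\in B}\,\vp_n(T^{\ve n}x)+H^{-1}\Vert\psi\Vert_2+o(1),\tag 2.6
\endalign
$$
where
$$
\vp_n=\Big(\sum_{w\in\Cal W_H}\big|\E_{h\in C_H}\psi(n+h)w(h)\,f_0\circ T^{\ve h}\big|^k\Big)^{1/k}.
$$
The function $\vp_n$ is bounded and continuous on $X$, and depends only on $n$ modulo $\frak m$. By Lemma 6(i), the first term in (2.6) tends to $\E_{y\in\cO/\frak m}\int\vp_y\,dm$. By H\"older's inequality and (2.4),
$$
\int\vp_y\,dm\ll(AH^\kappa)^{1/k}H^{-d}\Big(\sum_{h\in C_H}\psi(y+h)^2\Big)^{1/2}.
$$
The average of this over $y$ is $O(H^{\frac14-\frac d2}\Vert\psi\Vert_2)$. Hence
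$$
\limsup_B|\E_B\,\psi\Phi_\ve|\ll H^{-1/4}\ell^{9/2}\leq\ell^{-r-1}.
$$
With (2.3), this gives (2.2) and the lemma.

Since $\nu$ is invariant under units,
$$
\E_{n\in B}\,\nu(n)F(\ve n)F(\ve'n)=\E_{\ve B}\,\nu\Phi_{\ve'/\ve}.
$$
If $\ve$ is fixed and $B$ is a large $\eta$-thick box, then $\ve B$ is $\frac\eta2$-thick. So Lemma 5 applies to the functions $F(\ve n)$, with $M_{\ve\ve'}\leq\gamma(\ve'/\ve)$. By Lemma 7 the row sums are bounded, and we obtain

\proclaim{Theorem 8} Let $x$ be generic and satisfy {\rm(C)}, and assume {\rm(M)} or {\rm(D)}. For $f\in\Cal A$ and $0<\eta\leq1$ there is a constant $C$ such that, for every finite set $E\subset U$,
$$
\limsup_B\ \sup_a\ \sum_{\ve\in E}\Big(\E_{\pi\in\cP\cap B}\,a(\pi)\Big(f(T^{\ve\pi}x)-\int f\,dm\Big)\Big)^2\leq C.\tag 2.7
$$
Here $B$ runs over $\eta$-thick boxes and $a$ over functions $\cP\to[-1,1]$.
\endproclaim

For $a=1$, the term of index $\ve$ in (2.7) is the square of the error in the prime number theorem for the box $\ve B$.

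\noindent
{\bf Proof of Theorem 2.} It suffices to treat $f\in\Cal A$, since vague convergence to a probability measure implies convergence on bounded continuous functions. So we must show that $\E_{\cP_Y}F\to0$.

For each principal prime ideal $\fp$, choose a generator $\pi_\fp$ such that
$$
|\pi_\fp|_v\asymp(N\fp)^{1/d}\quad\text{ for all }v.\tag 2.8
$$
Every prime element is uniquely of the form $\ve\pi_\fp$ with $\ve\in U$. The set $S_Y=\{\pi_\fp;\ N\fp\leq Y\}$ lies in a box $B_Y$ whose sides all equal $c_1Y^{1/d}$, for a constant $c_1\geq1$. By (0.4), $|S_Y|\asymp|\cP\cap B_Y|$. Put
$$
b_Y(\ve)=\E_{\pi\in S_Y}F(\ve\pi).
$$

Let $E_Y\subset U$ be finite sets with $|\ve E_Y\triangle E_Y|=o(|E_Y|)$ for every $\ve\in U$. Assume that the boxes $\ve_0B_Y$, $\ve_0\in E_Y$, are $\eta$-thick. We claim that
$$
\E_{\ve\in E_Y}\,b_Y(\ve)^2\to0.\tag 2.9
$$
Fix a finite set $E\subset U$. Apply (2.7) to the box $\ve_0B_Y$, with $a$ the indicator of $\ve_0S_Y$. For large $Y$ and all $\ve_0\in E_Y$, this gives $\sum_{\ve\in E}b_Y(\ve\ve_0)^2\leq C'$, where $C'$ does not depend on $E$. Averaging over $\ve_0$,
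$$
\limsup_Y\ \E_{\ve\in E_Y}\,b_Y(\ve)^2\leq\frac{C'}{|E|}.
$$
Since $U$ is infinite, (2.9) follows. In particular, the average of $F$ over $E_YS_Y$ tends to $0$.

It remains to approximate $\cP_Y$ by such a set. Recall that $\ve\mapsto(\log|\ve|_v)_v$ has finite kernel, and maps $U$ onto a lattice in the $r$-dimensional space $\{\sum d_vy_v=0\}$. In both cases below, $E_Y$ is the preimage of a large dilate of a fixed simplex. It is therefore asymptotically invariant.

For the ordering (0.2), take $E_Y=\{\ve;\ \Vert\ve\Vert\leq e^\rho\}$, so that $|E_Y|\asymp\rho^r$. For $\ve\in E_Y$ we have $|\ve|_v\geq e^{-d\rho}\geq Y^{-1/(2d)}$. Hence $\ve B_Y$ is $\frac1{3d}$-thick for large $Y$. By (2.8), for each $\fp$ of norm at most $Y$, the set $\{\ve;\ \ve\pi_\fp\in\cP_Y\}$ differs from $E_Y$ by $O(\rho^{r-1})$ elements. Since $\rho\to\infty$, we get $\E_{\cP_Y}F\to0$.

For the ordering (0.1), fix $0<\eta<\frac1{4d}$ and take
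$$
E_Y=\{\ve;\ |\ve|_v\geq Y^{2\eta-1/d}\text{ for all }v\}.
$$
Then $|E_Y|\asymp(\log Y)^r$, and the boxes $\ve B_Y$, $\ve\in E_Y$, are $\eta$-thick for large $Y$. The height of $\pi$ equals
$$
|N\pi|\prod_v\max(1,|\pi|_v^{-1})^{d_v}.
$$
Let $Y$ be large and $Y^{1-\eta}<N\fp\leq Y$. By (2.8), $\ve\pi_\fp\in\cP_Y$ if $\ve\in E_Y$, and $\ve\pi_\fp\not\in\cP_Y$ if $|\ve|_v<Y^{-2\eta-1/d}$ for some $v$. This leaves $O(\eta(\log Y)^r)$ units undecided. The ideals of norm at most $Y^{1-\eta}$ contribute $O(Y^{1-\eta}(\log Y)^r)$ elements to $\cP_Y$ and to $E_YS_Y$. Therefore
$$
|\cP_Y\triangle E_YS_Y|\ll\eta|E_YS_Y|\ll\eta|\cP_Y|.
$$
So $\limsup|\E_{\cP_Y}F|\ll\eta$. Letting $\eta\to0$ completes the proof.

\bigskip

\noindent
{\bf (3). Unipotent Actions}

Let $G\subset SL_s(\Bbb R)$ be a closed connected group, $\Gamma$ a lattice, and $u$ as in Theorem 1. Take $X=G/\Gamma$, $T^n=u(n)$ and $\Cal A=C_c^\infty(X)$. We have $u(n)=\exp Z(n)$, where $Z$ is an injective linear map into the nilpotent matrices. We verify the hypotheses of Theorem 2 in turn.

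\noindent
{\bf Condition (C).} Let $f\in\Cal A$, with support $\Omega$. Then $|f(gy)-f(y)|\ll\Vert g-I\Vert$, uniformly in $y\in X$. The entries of $u(h)$ are polynomials in $h$ of degree less than $s$. So for $h,h_0\in C_H$,
$$
\Vert u(h-h_0)\,g\,u(h_0-h)-I\Vert\ll H^{2s}\Vert g-I\Vert.\tag 3.1
$$
Put $\delta=c_2H^{-2s-1}$, with $c_2>0$ small. Cover $\Omega$ by $O(\delta^{-\dim G})$ sets of the form $\{gy_i;\ \Vert g-I\Vert\leq\delta\}$.

Let $n\in\cO$. If no point $u(n+h)x$ with $h\in C_H$ lies in $\Omega$, take $w=0$ in (0.3). Otherwise $u(n+h_0)x=gy_i$ for some $h_0\in C_H$, some $i$, and some $g$ with $\Vert g-I\Vert\leq\delta$. By (3.1),
$$
|f(u(n+h)x)-f(u(h-h_0)y_i)|\leq\frac1H\quad\text{ for all }h\in C_H.
$$
Counting the pairs $(h_0,i)$, we see that (C) holds at every $x$, with
$$
\kappa=d+(2s+1)\dim G.\tag 3.2
$$
This exponent does not depend on $\Gamma$.

\noindent
{\bf Condition (M).} Let $G$ be semisimple without compact factors and $\Gamma$ irreducible. Then the action of $G$ on $X$ has strong spectral gap (\cite{K-S}; see \cite{B-E-G}, \S1.1). By Theorem 1.1 of \cite{B-E-G}, for each $k\geq2$ there is $\delta_k>0$ such that, for $f_1,\ldots,f_k\in\Cal A$ and $g_1,\ldots,g_k\in G$,
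$$
\int\prod_if_i(g_i^{-1}y)\,dm(y)-\prod_i\int f_i\,dm\ll_{f_1,\ldots,f_k}\Big(\min_{i\not=j}\Vert\text{\rm Ad}(g_i^{-1}g_j)\Vert\Big)^{-\delta_k}.
$$
Now $\text{\rm ad}\,Z(n)$ is a fixed polynomial in $\text{\rm Ad}\,u(n)$, and $n\mapsto\text{\rm ad}\,Z(n)$ is linear and injective. Hence $\Vert\text{\rm Ad}\,u(n)\Vert\gg\Vert n\Vert^{1/\dim G}$. Taking $g_i=u(-n_i)$ gives (M), even with a polynomial rate.

\noindent
{\bf Genericity.} We use Shah's extension of Ratner's equidistribution theorem (\cite{Sh}, Corollary 1.3), in the following case. Let $e_1,\ldots,e_d$ be a real basis of $K_\infty$, and let $u(K_\infty)x$ be dense. Then the averages of $\delta_{u(y)x}$ over the rectangles $\{\sum y_ie_i;\ 0\leq y_i\leq t_i\}$ converge to $m$ as $\min t_i\to\infty$. Changing the signs of the $e_i$, the same holds for rectangles centered at $0$.

\proclaim{Lemma 9} If $u(K_\infty)x$ is dense and $u(\cO)$ acts ergodically on $(X,m)$, then $x$ is generic.
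\endproclaim

\noindent
{\bf Proof.} Let $m'$ be a vague limit point of $\E_{n\in B}\,\delta_{u(n)x}$ as $z(B)\to\infty$. It is invariant under $u(\cO)$. Let $\Cal F$ be a fundamental parallelepiped for $\cO$ in $K_\infty$, and let $m''$ be the average of $u(y)_*m'$ over $y\in\Cal F$.

Then $m''$ is a limit of averages of $\delta_{u(y)x}$ over the sets $B+\Cal F$. In the standard coordinates of $K_\infty$, these sets lie in centered rectangles of comparable volume. By Shah's theorem, $m''$ is a probability measure and $m''\leq Cm$. Since it is invariant under $u(\cO)$, ergodicity gives $m''=m$.

So the ergodic measure $m$ is an average of the invariant probability measures $u(y)_*m'$. Almost all of these must equal $m$. Hence $m'=m$, which proves the lemma.

In the setting of Theorem 1, $u(\cO)$ is ergodic by (M). Thus Theorem 2 applies, and Theorem 1 is proved.

\bigskip

\noindent
{\bf (4). Further Comments and an Application to the Horocycle Flow}

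\noindent
{\bf (1).} Condition (D) covers actions built from the systems of \cite{B1}. Assume $r\geq1$, and let $l_1,\ldots,l_d:\cO\to\Bbb Z$ be the coordinates in our basis. Let $(X_i,T_i)$, $1\leq i\leq d$, be uniquely ergodic, weakly mixing two-sided subshifts with polynomial word complexity. Then for all $x_i\in X_i$, the points
$$
\big(T_1^{l_1(\pi)}x_1,\ldots,T_d^{l_d(\pi)}x_d\big),\qquad\pi\in\cP_Y,
$$
equidistribute with respect to the product measure.

To see this, let $\cO$ act on $j$ weakly mixing $\Bbb Z$-systems through pairwise non-proportional linear forms. We claim that every joining is the product. By induction, the first $j-1$ coordinates are independent. Choose $n$ in the kernel of the last form and of none of the others. It acts ergodically on the first $j-1$ coordinates jointly, and trivially on the last. So the last coordinate is independent of the others, as claimed.

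Write $l_i(n)=\text{\rm Tr}(\xi_in)$ with $\xi_i\in K$. The forms $l_i(\ve n)$ and $l_j(n)$ are proportional only if $\ve\xi_i/\xi_j\in\Bbb Q$, and this happens for finitely many units. The claim, applied to $d$ and to $2d$ forms, now gives unique ergodicity and (D). Condition (C) holds with $\Cal A$ the locally constant functions.

One may take for $T_i$ any weakly mixing rank-one subshift with bounded spacers and cutting parameters $w_n\leq h_n^C$, in the notation of \cite{B1}. Indeed, if $h_n\leq H<h_{n+1}$, every word of length $H$ occurs in some $B_{n+1}1^aB_{n+1}$. So there are $O(H^{C+1})$ such words.

\noindent
{\bf (2).} Condition (C) cannot be replaced by zero entropy. The set $\cP$ has upper Banach density zero. Indeed, apart from the generators of finitely many ideals, which lie on finitely many hypersurfaces, it avoids any given finite set of prime ideals.

Take a point of one of the subshifts in (1), viewed as a function on $\cO$, and make it constant on $\cP$. Its orbit closure has the same unique invariant measure as before. So it has zero entropy and satisfies (D), but the conclusion of Theorem 2 fails.

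\noindent
{\bf (3).} The coefficients $a(\pi)$ in Theorem 8 are arbitrary. So Theorems 1 and 2 remain true, with the same proof, for the generators of any set of principal prime ideals of positive lower relative density. This also shows the limit of the method. Over $\Bbb Q$ such a statement is false, since one may select the primes $p$ according to the position of $T^px$.

\noindent
{\bf (4).} Finally let $K=\Bbb Q$ and $G=PSL_2(\Bbb R)$, embedded in $SL_3(\Bbb R)$ by the adjoint representation. There are no units to use, and we apply Lemma 5 to distinct orbits instead.

Consider the non-periodic points $x$ of all the spaces $G/\Gamma$, and let $\Gamma_x$ be the stabilizer of $x$. Write $x\sim y$ if $\Gamma_{u(t)x}$ and $\Gamma_y$ are commensurable for some $t\in\Bbb R$. This is an equivalence relation.

If $g\Gamma\sim g'\Gamma$, then ${g'}^{-1}u(t)g$ lies in the commensurator of $\Gamma$ for some $t$. The commensurator is countable. So a class meets each $G/\Gamma$ in countably many horocycles. The lattices commensurable with $\Gamma$ are finitely generated subgroups of the commensurator. So a class meets $G/\Gamma'$ for only countably many conjugacy classes of $\Gamma'$.

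Let $x\in G/\Gamma$ and $y\in G/\Gamma'$ be non-periodic. By Ratner's theorem \cite{R}, the orbit $(u(t)x,u(t)y)$ is equidistributed in a closed orbit of finite volume of a closed connected group $L\subset G\times G$, which contains the diagonal horocycle group. Each coordinate is equidistributed in its own space, so $L$ projects onto both factors.

Since $G$ is simple, either $L=G\times G$, or $L$ is the graph of an automorphism that fixes every $u(t)$. Such an automorphism is conjugation by some $u(t_0)$. In the second case, finiteness of the volume means that $\Gamma_{u(t_0)x}\cap\Gamma_y$ is a lattice, and so $x\sim y$.

Thus if $x\not\sim y$, the orbit of $(x,y)$ is dense. The map $u(1)\times u(1)$ is mixing, so $(x,y)$ is generic for the product measure by Lemma 9.

For each $\Gamma$, choose a sequence in $C_c^\infty(G/\Gamma)$ that is uniformly dense in $C_c(G/\Gamma)$. Subtract the means and rescale as in \S2, to obtain functions $f_i$, $i\geq1$, of mean zero with $|f_i|\leq1$. Put
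$$
\Delta_Y(x)=\sum_{i\geq1}2^{-i}\big(\E_{p\leq Y}f_i(u(p)x)\big)^2.
$$

Let $x_1,\ldots,x_J$ be pairwise inequivalent, possibly in different spaces. Fix $i$ and put $F_j(n)=f_i(u(n)x_j)$. By (3.2), these functions have complexity $(A,\kappa)$ for some $A$, with an absolute $\kappa$. Apply Lemma 5 to the boxes $[-Y,Y]$, with $\eta=1$ and with $a$ the indicator of the positive primes. By (1.10), $M_{jj}\ll1$. By (0.5) and Lemma 6(ii), $M_{jj'}=0$ for $j\not=j'$. Summing over $i$, we get
$$
\limsup_{Y\to\infty}\sum_{j=1}^J\Delta_Y(x_j)\leq C_0,\tag 4.1
$$
where $C_0$ is an absolute constant. Define
$$
\Delta(x)=\liminf_{W\to\infty}\frac1{\log W}\sum_{2\leq Y\leq W}\frac{\Delta_Y(x)}Y.
$$
By (4.1), $\sum_j\Delta(x_j)\leq C_0$. So at most $C_0/\delta$ classes contain a point with $\Delta(x)\geq\delta$. Hence only countably many classes contain a point with $\Delta(x)>0$.

Suppose $\Delta(x)=0$. Choose $W_j$ with $\log W_{j-1}=o(\log W_j)$, such that the logarithmic average of $\Delta_Y(x)$ up to $W_j$ is at most $4^{-j}$. The set
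$$
\bigcup_j\{W_{j-1}<Y\leq W_j;\ \Delta_Y(x)\leq2^{-j}\}
$$
has upper logarithmic density one, and $\Delta_Y(x)\to0$ along it. This establishes

\proclaim{Theorem 10} Let $\Gamma$ be a lattice in $PSL_2(\Bbb R)$. For all non-periodic $x$ outside a countable union of horocycles, $\E_{p\leq Y}\,\delta_{u(p)x}\to m$ as $Y\to\infty$ in a set of upper logarithmic density one. In particular $\{u(p)x\}$ is dense. Apart from countably many conjugacy classes of lattices $\Gamma$, this holds for every non-periodic $x$.
\endproclaim

\Refs
\widestnumber\key{B-E-G}

\ref\key B1 \by J. Bourgain \paper On the correlation of the Moebius function with rank-one systems \jour J. Anal. Math. \vol 120 \yr 2013\endref

\ref\key B2 \by J. Bourgain \paper An approach to pointwise ergodic theorems \inbook Lecture Notes in Math. 1317 \yr 1988\endref

\ref\key B-E-G \by M. Bj\"orklund, M. Einsiedler, A. Gorodnik \paper Quantitative multiple mixing \jour J. Eur. Math. Soc. \vol 22 \yr 2020 \finalinfo arXiv:1701.00945\endref

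\ref\key B-S-Z \by J. Bourgain, P. Sarnak, T. Ziegler \paper Disjointness of Moebius from horocycle flows \inbook From Fourier analysis and number theory to Radon transforms and geometry \publ Springer \yr 2013\endref

\ref\key F-K-R \by G. Forni, A. Kanigowski, M. Radziwi\l\l \paper Horocycle flows at product of two primes \finalinfo arXiv:2409.16687\endref

\ref\key G \by P. X. Gallagher \paper A larger sieve \jour Acta Arith. \vol 18 \yr 1971\endref

\ref\key G-T \by B. Green, T. Tao \paper Restriction theory of the Selberg sieve, with applications \jour J. Th\'eor. Nombres Bordeaux \vol 18 \yr 2006\endref

\ref\key K-L-R \by A. Kanigowski, M. Lema\'nczyk, M. Radziwi\l\l \paper Prime number theorem for analytic skew products \jour Ann. of Math. \vol 199 \yr 2024\endref

\ref\key K-R \by A. Kanigowski, M. Radziwi\l\l \paper Density of orbits of horocycle flows at sub-quadratic polynomial times \finalinfo arXiv:2510.21964\endref

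\ref\key K-S \by D. Kelmer, P. Sarnak \paper Strong spectral gaps for compact quotients of products of $PSL(2,\Bbb R)$ \jour J. Eur. Math. Soc. \vol 11 \yr 2009\endref

\ref\key Ka \by I. K\'atai \paper A remark on a theorem of H. Daboussi \jour Acta Math. Hungar. \vol 47 \yr 1986\endref

\ref\key Kz \by A. Katz \paper On mixing and sparse ergodic theorems \jour J. Mod. Dyn. \vol 17 \yr 2021\endref

\ref\key M \by G. Margulis \paper Problems and conjectures in rigidity theory \inbook Mathematics: frontiers and perspectives \publ Amer. Math. Soc. \yr 2000\endref

\ref\key Mc \by T. McAdam \paper Almost-prime times in horospherical flows on the space of lattices \jour J. Mod. Dyn. \vol 15 \yr 2019\endref

\ref\key R \by M. Ratner \paper Raghunathan's topological conjecture and distributions of unipotent flows \jour Duke Math. J. \vol 63 \yr 1991\endref

\ref\key R-R \by O. Ramar\'e, I. Ruzsa \paper Additive properties of dense subsets of sifted sequences \jour J. Th\'eor. Nombres Bordeaux \vol 13 \yr 2001\endref

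\ref\key S-U \by P. Sarnak, A. Ubis \paper The horocycle flow at prime times \jour J. Math. Pures Appl. \vol 103 \yr 2015\endref

\ref\key Sh \by N. Shah \paper Limit distributions of polynomial trajectories on homogeneous spaces \jour Duke Math. J. \vol 75 \yr 1994\endref

\ref\key St \by L. Streck \paper Non-concentration of primes in $\Gamma\backslash PSL_2(\Bbb R)$ \finalinfo arXiv:2303.07781\endref

\ref\key V \by W. Veech \paper Unique ergodicity of horospherical flows \jour Amer. J. Math. \vol 99 \yr 1977\endref

\endRefs

\enddocument
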